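\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\e{{\varepsilon}}
\def\bd{{\rm bd}\,}
\def\dg{^{\circ}}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{The sharp bound on the total curvature of shortest paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the total curvature of a shortest path on the boundary
of a convex body in ${\mathbb R}^3$ can be. For polytopes and for general
bodies alike, the least upper bound is
$2\pi+4\arcsin(2/\pi)+2\sqrt{\pi^2-4}=13.889\ldots$. The best previous upper
bound was $1000^{1000}$, and the answer was expected to be only a little
above $2\pi$. We show that the unit tangent of a shortest path on a smooth,
positively curved surface traces a self-contracted curve followed by a
self-expanding one, and we find the sharp bound on the length of such curves
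on the sphere. An example shows that nothing is lost in either step.
\end{abstract}
\maketitle

\section{Introduction}

The {\em total curvature\/} $t(P)$ of a polygonal path $P$ is the sum of its
exterior angles. For a general path it is the supremum of this sum over
inscribed polygonal paths. For a smooth path it equals the length of the
{\em tangent indicatrix}, the curve traced on $S^2$ by the unit tangent.

Let $\mathcal T$ be the set of total curvatures of shortest paths on
boundaries of convex polytopes in ${\mathbb R}^3$. Agarwal, Har-Peled, Sharir
and Varadarajan \cite{AHSV} asked whether $\mathcal T$ is bounded. The planar
analogue has supremum $2\pi$. B\'ar\'any, Kuperberg and Zamfirescu \cite{BKZ}
proved boundedness for polytopes with bounded ratio of circumradius to
inradius. They also showed that $\sup\mathcal T>2\pi$, and that a shortest
path can spiral arbitrarily many times. Lebedeva and Petrunin \cite{LP} then
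proved $\sup\mathcal T\le1000^{1000}$, and stated the expectation that the
optimal bound exceeds $2\pi$ only slightly.

Here we find the optimal bound. Put
$$\Lambda=\max_{0\le a\le\pi}\,(2a+\pi\sin a)
=\pi+2\arcsin\frac2\pi+\sqrt{\pi^2-4}=6.9445\ldots .$$
We prove, in Theorems~\ref{upper} and~\ref{example} below, that
$$\sup\mathcal T=2\Lambda=13.889\ldots,$$
and that the same bound holds on every convex body in ${\mathbb R}^3$. In
particular the total curvature can exceed $4\pi$.

A curve $x$ is {\em self-expanding\/} if, for every $s$, the distance from
$x(s)$ to $x(t)$ is nondecreasing for $t\ge s$. It is {\em self-contracted\/}
if its reverse is self-expanding. In section~\ref{split} we show that the
tangent indicatrix of a shortest path consists of a self-contracted arc
followed by a self-expanding arc. The nearest earlier result is the geometric
growth of the twists of a spiralling shortest path towards its ends, found in
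\cite{LP}.

In section~\ref{sphere} we prove that a self-expanding curve on $S^2$ has
length at most $\Lambda$. In the plane such a curve is no longer than the
perimeter of its convex hull. This is due to Manselli and Pucci \cite{MP};
see also Icking, Klein and Langetepe \cite{IKL}. Giannotti and Spiro
\cite{GS} extended it to spherical curves of diameter less than $\pi/2$. We
start from their method, but their inequality fails for large spherical
curves, as $\Lambda>2\pi$. Our task is to estimate the excess exactly.

In section~\ref{ex} we construct polytopes on which the bound is approached.
The construction borrows a zigzag of cycloids from \cite{IKL}, and the idea
of working at widely separated scales from the spiralling example of
\cite{BKZ}.

\section{Splitting the tangent indicatrix}\label{split}

In this section $K$ is a convex body with smooth boundary of positive
curvature, and $\gamma:[0,1]\to\bd K$ is a shortest path, scaled to have unit
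speed. Let $T_t=\gamma'(t)$, and let $H_t\supset K$ be the supporting
half-space at $\gamma(t)$, with outer unit normal $n_t$. Then
$T_t'=-k(t)n_t$ with $k>0$. Unwinding the two ends of $\gamma$ gives the
points
$$\tau_t=\gamma(t)-tT_t,\qquad \sigma_t=\gamma(t)+(1-t)T_t$$
of $\bd H_t$. They satisfy $\tau_t'=tk\,n_t$ and $\sigma_t'=-(1-t)k\,n_t$.
Reversing $\gamma$ exchanges their roles. The idea of unwinding a shortest
path to obtain information on its supporting planes also occurs in \cite{LP}.

Call a path {\em free\/} if it avoids the interior of $K$, and let $D(x,y)$
be the least length of a free path from $x$ to $y$. The nearest point map
onto $K$ shows that on $\bd K$ this is the intrinsic distance.

\begin{lemma}\label{unwind}
If $s\le u$, then $D(\tau_s,\sigma_u)=1$.
\end{lemma}

\begin{proof}
The path which follows $\gamma$ on $[s,u]$ and is straight at both ends is
free and has length $1$. For the lower bound, let $q\notin{\rm int}\,K$ lie
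in $H_s$ for all $s\le u$. We claim that $D(\tau_s,q)$ is nondecreasing on
$[0,u]$. For $s>0$ and small $\e>0$ the point
$\tau_{s+\e}=\tau_s+\e sk\,n_s+O(\e^2)$ lies outside $H_s$. The nearest point
map onto $H_s$ fixes $q$, keeps free paths free and does not lengthen them.
It takes $\tau_{s+\e}$ to a point of $\bd H_s$ within $O(\e^2)$ of $\tau_s$.
Hence $D(\tau_{s+\e},q)\ge D(\tau_s,q)-O(\e^2)$, and the claim follows.

With $q=\gamma(1)$ we get $D(\tau_s,\gamma(1))\ge1$ for all $s$. By symmetry
$D(\gamma(0),\sigma_u)\ge1$. This forces $\sigma_u\in H_s$ for $s<u$, since
otherwise the segment from $\gamma(s)$ to $\sigma_u$ would be free and
shorter than $1-s$. Now apply the claim with $q=\sigma_u$.
\end{proof}

For $s<u$ put $U=\sigma_u-\tau_s$ and
$$g(s,u)=1-|U|^2,\qquad A(s,u)=U\cdot n_u,\qquad B(s,u)=-U\cdot n_s .$$
Thus $A$ is the depth of $\tau_s$ in $H_u$, and $B$ is the depth of
$\sigma_u$ in $H_s$. We have $g>0$, because $\gamma$ is nowhere straight.

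\begin{lemma}\label{dihedral}
For $s<u$ we have $A,B>0$ and
\begin{equation}\label{AB}
4A(s,u)B(s,u)\ge g(s,u)\,|n_s+n_u|^2 .
\end{equation}
For $s<t<u$ we have $g(s,u)>g(s,t)$, $g(s,u)>g(t,u)$, and
\begin{align}
g(s,u)B(s,t)-g(s,t)B(s,u)&\ge|\sigma_t-\sigma_u|\sqrt{g(s,t)g(s,u)},
\label{ball1}\\
g(s,u)A(t,u)-g(t,u)A(s,u)&\ge|\tau_t-\tau_s|\sqrt{g(t,u)g(s,u)}.
\label{ball2}
\end{align}
\end{lemma}

\begin{proof}
If $A\le0$ or $B\le0$, the segment $[\tau_s,\sigma_u]$ is free, contrary to
Lemma~\ref{unwind}. In particular $n_s\ne n_u$. If $n_s=-n_u$, then
(\ref{AB}) is trivial. Otherwise $H_s\cap H_u$ is a wedge with an angle
$\omega$, and $\tau_s,\sigma_u$ lie on its faces at distances $A/\sin\omega$
and $B/\sin\omega$ from the edge. Join them on the boundary of the wedge.
This path is free, so unfolding the wedge gives
$$1\le|U|^2+\frac{2AB(1+\cos\omega)}{\sin^2\omega}
=|U|^2+\frac{4AB}{|n_s+n_u|^2}.$$
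This is (\ref{AB}).

Now fix $s$, and write $g,A,B$ for the values at $(s,t)$. We have
$\partial_tg=2(1-t)kA>0$. Let $z\notin{\rm int}\,H_s$ and $v=z-\sigma_t$.
Then $v\cdot n_s\ge B$, and by (\ref{AB})
$$4(v\cdot n_s)(v\cdot n_t)\le|v|^2|n_s+n_t|^2\le4|v|^2AB/g .$$
So $v\cdot n_t\le|v|^2A/g$. Since $\partial_t|v|^2=2(1-t)k\,v\cdot n_t$, the
ratio $g(s,t)/|z-\sigma_t|^2$ is nondecreasing in $t$. Consequently $H_s$
contains the set
$$\{z:\ g(s,u)|z-\sigma_t|^2<g(s,t)|z-\sigma_u|^2\}.$$
This set is a ball, whose centre and radius are
$$\frac{g(s,u)\sigma_t-g(s,t)\sigma_u}{g(s,u)-g(s,t)}
\qquad\mbox{and}\qquad
\frac{|\sigma_t-\sigma_u|\sqrt{g(s,t)g(s,u)}}{g(s,u)-g(s,t)} .$$
The depth of the centre in $H_s$ is at least the radius, which is
(\ref{ball1}). The remaining statements follow by reversing $\gamma$.
\end{proof}

The next lemma is purely algebraic. In it $\{i,j\}=\{1,2\}$.

\begin{lemma}\label{algebra}
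Let $d_1,d_2$ be vectors and $\alpha_1,\alpha_2$ unit vectors. Suppose that
$g_1$, $g_2$, $g=g_1+g_2+2d_1\cdot d_2$ and $b_i=(d_i-d_j)\cdot\alpha_i$ are
positive. Then the inequalities
$$g_1g_2\ge|d_1|^2|d_2|^2,\qquad 4b_1b_2\ge g|\alpha_1+\alpha_2|^2,$$
$$g\,d_i\cdot\alpha_i-g_ib_i>|d_j|\sqrt{gg_i}\qquad(i=1,2)$$
cannot all hold.
\end{lemma}

\begin{proof}
Suppose they do. Then $d_1,d_2\ne0$. Put $w_i=\sqrt{g_i/g}$. Whenever
$0<v_i\le w_i$ we have
\begin{equation}\label{vi}
d_i\cdot\alpha_i-v_i^2b_i>v_i|d_j| .
\end{equation}
If $d_1\cdot d_2\le0$, then $w_1^2+w_2^2\ge1$, and we can take
$v_1^2+v_2^2=1$. The left side of (\ref{vi}) is then $V\cdot\alpha_i$, where
$V=v_2^2d_1+v_1^2d_2$. So $|V|$ exceeds both $v_1|d_2|$ and $v_2|d_1|$. This
contradicts $|V|^2\le v_2^2(v_2|d_1|)^2+v_1^2(v_1|d_2|)^2$.

Hence the angle $\psi$ between $d_1$ and $d_2$ has $c=\cos\psi>0$. From
$$1=w_1^2+w_2^2+2c|d_1||d_2|/g\le w_1^2+w_2^2+2cw_1w_2$$
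we see that $v_i\in(0,w_i]$ can be chosen with $v_1^2+v_2^2+2cv_1v_2=1$. Then
$v_i<1$, and $2cv_1v_2\ge1-w_1^2-w_2^2$ gives $v_1v_2\ge|d_1||d_2|/g$.

We may assume that $\alpha_1,\alpha_2$ lie in a plane containing $d_1,d_2$.
Indeed, let their projections to such a plane be $\lambda_i\alpha_i'$, with
$|\alpha_i'|=1$ and $0<\lambda_i\le1$. Then (\ref{vi}) holds for
$\alpha_i'$. So does the inequality for $b_1b_2$, because
$|\alpha_1+\alpha_2|^2\ge\lambda_1\lambda_2|\alpha_1'+\alpha_2'|^2$.

Put $p_i=\alpha_i\cdot d_i/|d_i|$ and $q_i=\alpha_i\cdot d_j/|d_j|$. Write
the left side of (\ref{vi}) as $u_iv_i|d_j|$, so that $u_i>1$. Since
$b_i=|d_i|p_i-|d_j|q_i$,
$$(1-v_i^2)|d_i|p_i=v_i|d_j|(u_i-v_iq_i),\qquad
(1-v_i^2)b_i=|d_j|(v_iu_i-q_i).$$
Also $(1-v_1^2)(1-v_2^2)=v_1v_2N$, where $N=v_1v_2+2c$. Multiplying, we get
$$(u_1-v_1q_1)(u_2-v_2q_2)=Np_1p_2,\qquad
(v_1u_1-q_1)(v_2u_2-q_2)\ge\tfrac N4|\alpha_1+\alpha_2|^2 .$$
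Subtraction shows that
\begin{multline*}
\Phi(u_1,u_2)=(1-v_1v_2)(u_1u_2-q_1q_2)+(v_1-v_2)(u_1q_2-u_2q_1)\\
+N\left(\tfrac14|\alpha_1+\alpha_2|^2-p_1p_2\right)\le0 .
\end{multline*}
As $1-v_1v_2>|v_1-v_2|$, the function $\Phi$ is strictly increasing in each
variable for $u_1,u_2\ge1$. So $\Phi(1,1)<0$.

Let $d_1,d_2,\alpha_1,\alpha_2$ have polar angles
$\frac\psi2$, $-\frac\psi2$, $\eta_1-\frac\psi2$, $\frac\psi2-\eta_2$. Put
$\eta=(\eta_1+\eta_2)/2$, $X=\sin\eta$ and $Y=\sin((\eta_1-\eta_2)/2)$. Then
$q_i=\cos\eta_i$ and $p_i=\cos(\eta_i-\psi)$, whence
$$1-q_1q_2=X^2+Y^2,\qquad q_2-q_1=2XY,\qquad p_1p_2=\cos^2(\eta-\psi)-Y^2,$$
and $\frac14|\alpha_1+\alpha_2|^2=\cos^2(\eta-\frac\psi2)$. With $M=1+2c$
this gives
$$\Phi(1,1)=(1-v_1v_2)X^2+2(v_1-v_2)XY+MY^2
-N\sin\tfrac\psi2\,\sin(2\eta-\tfrac{3\psi}2).$$
Now $M(1-v_1v_2)-(v_1-v_2)^2=N$ and $M\sin\frac\psi2=\sin\frac{3\psi}2$.
Therefore
$$M\Phi(1,1)=\bigl(MY+(v_1-v_2)X\bigr)^2+N\sin^2(\eta-\tfrac{3\psi}2)\ge0,$$
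a contradiction.
\end{proof}

\begin{theorem}\label{splitting}
There is $t_0\in[0,1]$ such that the curve $t\mapsto T_t$ is self-contracted
on $[0,t_0]$ and self-expanding on $[t_0,1]$.
\end{theorem}

\begin{proof}
Call $t$ {\em left-bad\/} if $T_t\cdot n_s>0$ for some $s<t$, and
{\em right-bad\/} if $T_t\cdot n_u<0$ for some $u>t$. For $s<t<u$ put
$d_1=\tau_t-\tau_s$, $d_2=\sigma_t-\sigma_u$, $g_1=g(s,t)$ and $g_2=g(t,u)$.
Then
$$\sigma_t-\tau_s=T_t+d_1,\qquad\sigma_u-\tau_t=T_t-d_2,\qquad
\sigma_u-\tau_s=T_t+d_1-d_2,$$
so $g(s,u)=g_1+g_2+2d_1\cdot d_2$. From
$|tT_t+d_1|=|\gamma(t)-\tau_s|\le t$ and its mirror image we get
\begin{equation}\label{gi}
g_1\ge\frac{1-t}t|d_1|^2,\qquad g_2\ge\frac t{1-t}|d_2|^2 .
\end{equation}

First, no $t$ is both left-bad and right-bad. Suppose that
$f_1=T_t\cdot n_s$ and $f_2=-T_t\cdot n_u$ are positive, and take
$\alpha_1=-n_s$, $\alpha_2=-n_u$. In the notation of Lemma~\ref{algebra},
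\begin{align*}
B(s,t)&=d_1\cdot\alpha_1-f_1,& B(s,u)&=b_1-f_1,\\
A(t,u)&=d_2\cdot\alpha_2-f_2,& A(s,u)&=b_2-f_2 .
\end{align*}
So Lemma~\ref{dihedral} and (\ref{gi}) give all the inequalities of
Lemma~\ref{algebra}, which is impossible.

Next suppose that $s<t\le\frac12$ and $T_t\cdot n_s>0$. Then
$A(s,t)=d_1\cdot n_t$ and $B(s,t)<-d_1\cdot n_s$. By (\ref{AB}) and
(\ref{gi}),
$$g_1|n_s+n_t|^2<4(d_1\cdot n_t)(-d_1\cdot n_s)\le|d_1|^2|n_t-n_s|^2
\le g_1|n_t-n_s|^2 .$$
Thus $n_s\cdot n_t<0$, that is, $\partial_t(T_t\cdot n_s)>0$. It follows that
if $t\le\frac12$ is left-bad, then so is all of $[t,\frac12]$. Likewise, if
$t\ge\frac12$ is right-bad, then so is all of $[\frac12,t]$.

If $t$ were left-bad and $t'\ge t$ right-bad, the point of $[t,t']$ nearest
to $\frac12$ would be both. So there is $t_0$ with no left-bad point before
it and no right-bad point after it. The theorem follows, since
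$\partial_s(T_s\cdot T_t)=-k(s)\,n_s\cdot T_t$.
\end{proof}

\section{The length of self-expanding spherical curves}\label{sphere}

Let $x:[0,L]\to S^2$ be a self-expanding $C^1$ curve of unit speed. Thus
$x(t')\cdot x'(t)\le0$ for $t'\le t$. If $\sum\lambda_ix(t_i)=0$ with all
$\lambda_i>0$, and $t_1$ is the largest $t_i$, then $x(t_1)\cdot x'(t)=0$ for
all $t\ge t_1$, which forces $t_1=L$. So, after shortening $x$ arbitrarily
little, we may assume that it lies in an open hemisphere. Distances and
convex hulls in this section are spherical, and $1\dg$ stands for $\pi/180$.

Let $C_t$ be the convex hull of $x([0,t])$, and let $2s(t)<2\pi$ be its
perimeter. For $t<t'$ the bisector of $x(t)$ and $x(t')$ separates $x(t')$
from $C_t$, so the curve never returns to $C_t$. The tangent cone of $C_t$ at
$x(t)$ contains $-x'(t)$, and its sides make angles
$\theta_1,\theta_2\le\pi/2$ with this vector. Put $\phi=\theta_1+\theta_2$.

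We use the first variation of the perimeter, as in \cite{MP,GS}. For
$z\notin C_t$, the boundary of ${\rm conv}(C_t\cup\{z\})$ is a string
stretched around $C_t$ by $z$. When $z$ moves with unit speed, each of the
two branches ending at $z$ grows at a rate equal to the cosine of the angle
between its prolongation and the velocity. As $z\to x(t)$ from the direction
$x'(t)$, these angles tend to $\theta_1$ and $\theta_2$. Since $C_{t+\e}$
contains $C_t$ and $x(t+\e)$, we obtain two facts.
\begin{enumerate}
\item[(i)] The lower right derivative of $2s(t)$ is at least
$\cos\theta_1+\cos\theta_2$. This is at least $1$ if $\phi\le\pi/2$, and at
least $\sin\phi$ otherwise.
\item[(ii)] As long as a point $q$ stays on $\bd C_t$, the lengths of both
boundary arcs from $q$ to $x(t)$ are nondecreasing.
\end{enumerate}

Call $t$ {\em obtuse\/} if $\phi>\pi/2$. Then each side of the tangent cone
contains an earlier point of the curve, because the directions from $x(t)$ to
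nearby earlier points tend to $-x'(t)$. So $\phi<\pi$, and $C_t$ has two
edges at $x(t)$. Their other endpoints $q_1,q_2$ are extreme points of $C_t$
and lie on the curve. Let $r\ge b$ be the lengths of these edges, and let $c$
be the distance from $q_1$ to $q_2$. Let $\ell$ be the length of the rest of
$\bd C_t$, which we call the {\em back arc}. The earlier of $q_1,q_2$ is at
distance at least $c$ from $x(t)$, so $r\ge c$. Put
$$m=\frac{\ell+c}2,\qquad\xi=r-c\ge0,\qquad\zeta=\ell-c\ge0,\qquad
h=\log\tan\frac\phi2>0 .$$
Let $\rho=1/\sin\phi-1=\cosh h-1$ at obtuse moments, and $\rho=0$ at the
others. By (i) we may regard $\rho$ as a function of $s$, extended by zero
up to $s=\pi$, and
\begin{equation}\label{L}
L\le2\pi+2\int_0^\pi\rho\,ds .
\end{equation}

The triangle $x(t)q_1q_2$ has half-perimeter $s_0=s-\zeta/2$. The half-angle
formula reads
\begin{equation}\label{half}
e^{2h}=\frac{\sin(s_0-r)\sin(s_0-b)}{\sin s_0\,\sin(s_0-c)} .
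\end{equation}
Equivalently, with $\alpha=(r+c-\pi)/2$,
\begin{equation}\label{half2}
h=\artanh\left(\tan\alpha\tan\tfrac b2\right)
-\artanh\left(\tan\tfrac\xi2\cot\tfrac b2\right).
\end{equation}
Hence $\alpha>0$. Note that $\alpha+b/2=s_0-\pi/2$.

We compare $x$ with a model in which $C_t$ is an isosceles triangle with
$r=c=\ell=a$. For $\pi/2<a\le s<\pi$ put
$$h_a(s)=\frac12\log\frac{\sin(2a-s)}{\sin s}
=\artanh\bigl(\tan(a-\tfrac\pi2)\tan(s-a)\bigr).$$
Let $\rho_a=\cosh h_a-1$, and $\rho_a=0$ for $s<a$. As a function of $a$,
$h_a(s)$ increases while $2a-s\le90\dg$ and decreases afterwards. By
(\ref{half2}), at every obtuse moment
\begin{equation}\label{env}
h\le h_{(r+\ell)/2}(s),\qquad\mbox{and so}\qquad
\tanh h\le\tan^2\left(\tfrac s2-\tfrac\pi4\right).
\end{equation}
For $s\le150\dg$ this gives $\tanh h\le\frac13$. In that range
$\rho\le0.546\tanh^2h<0.061$, and the same holds for $\rho_a$. Therefore
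\begin{equation}\label{E}
E=2\int_0^{150\dg}\rho\,ds\le4\cdot0.546\int_0^{\pi/6}\tan^4u\,du<0.023 .
\end{equation}
For $120\dg\le a\le150\dg$ put
$$F(a)=2\int_0^{150\dg}\rho_a\,ds,\qquad
J(a)=2\int_{150\dg}^{180\dg}\rho_a\,ds .$$
The function $F$ is decreasing. Since
$\sin a\arcsin\frac{\sin(s-a)}{\sin a}$ is a primitive of $\cosh h_a$,
\begin{gather}
2\pi+F(a)+J(a)=2a+\pi\sin a\le\Lambda,\label{model}\\
J(a)=2\sin a\,\arccos\frac{\sin(150\dg-a)}{\sin a}-\frac\pi3 .\label{J}
\end{gather}

The next two lemmas describe the past of an obtuse moment $t$. Let $t_*<t$
be the moment at which the curve visits the later of $q_1,q_2$.

\begin{lemma}\label{past}
The set $C_{t_*}$ is bounded by two arcs from $q_1$ to $q_2$, one of length
$\ell$ and the other of length at most $r$. In particular
$2s(t_*)\le r+\ell$. At every obtuse moment $t'\in(t_*,t)$ the corresponding
quantities satisfy $r'\le r$ and $m'\ge m$.
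\end{lemma}

\begin{proof}
The great circle through $q_1,q_2$ meets $C_t$ in the chord $q_1q_2$, which
lies in $C_{t_*}$. So on $(t_*,t]$ the curve stays strictly on one side of
this circle. Hence the back arc is part of $\bd C_{t'}$ for all
$t'\in[t_*,t]$. The rest of $\bd C_{t'}$ consists of two arcs from $x(t')$ to
$q_1$ and $q_2$. By (ii) both have length at most $r$, and at $t'=t_*$ one of
them is a point. This proves the first statement.

If $t'$ is obtuse, its two edges are parts of these arcs, since $q_1,q_2$ are
extreme points. So $r'\le r$, and the back arc at $t'$ contains the back arc
at $t$. The triangle inequality then gives $\ell'+c'\ge\ell+c$.
\end{proof}

\begin{lemma}\label{early}
Put $\delta=\xi+\zeta$. If $c\ge\pi/2$ and $\delta\tan\frac c2<\frac12$, then
$$2\int_0^{s(t_*)}\rho\,ds\le\kappa\delta,\qquad\mbox{where}\quad
\kappa=\frac{\tan\frac c2}{2-\delta\tan\frac c2}
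\int_0^{c-\frac\pi2+\frac\delta2}\sin^2u\,du .$$
\end{lemma}

\begin{proof}
Take as poles the two points of the great circle through $q_1,q_2$ at
distance $\pi/2$ from the midpoint of the chord, and measure longitude from
the chord. Suppose the back arc reaches longitude $u\le\pi/2$. Reflecting
$q_2$ in that meridian, we get
$\cos\ell\le\cos c-2\cos^2\frac c2\,\sin^2u$. Since
$\cos c-\cos\ell\le\zeta\sin c$, it follows that
$\sin^2u\le\zeta\tan\frac c2<\frac12$. The same holds, with $\xi$ in place of
$\zeta$, for the other arc of $\bd C_{t_*}$. As $\sin^2$ is convex on
$[0,\pi/4]$, the set $C_{t_*}$ lies in a lune whose angle $w<\pi/2$ satisfies
$$\sin^2\tfrac w2\le\tfrac\delta2\tan\tfrac c2 .$$

Let $t'\le t_*$ be obtuse, and consider its triangle, with sides $r',b',c'$.
The angle $\psi'$ opposite $r'$ is at least $\phi'$. We claim that the third
angle $\omega$ is at most $w$. The polar triangle has vertices $e_1,e_2,e_3$
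with $e_3\cdot e_1>0$, $e_3\cdot e_2>0$ and $\angle(e_1,e_2)=\pi-\omega$. It
contains two points at distance $\pi-w>\pi/2$. Write them as nonnegative
combinations of the $e_i$ and delete the terms with $e_3$. This increases
neither their norms nor their negative inner product, so it does not decrease
the angle between them. Thus $\pi-w\le\pi-\omega$.

By Napier's analogy and $r'\le s'$,
$$\sinh h'=|\cot\phi'|\le\Bigl|\cot\frac{\phi'+\psi'}2\Bigr|
=\frac{-\cos\frac{r'+c'}2}{\cos\frac{r'-c'}2}\tan\frac\omega2
\le-\cos r'\tan\frac\omega2\le-\cos s'\tan\frac w2 .$$
So $2\rho\le\sinh^2h'\le\cos^2s'\tan^2\frac w2$. Now integrate over
$\pi/2\le s'\le s(t_*)$, using $s(t_*)\le c+\delta/2$.
\end{proof}

\begin{theorem}\label{length}
A self-expanding $C^1$ curve of unit speed on $S^2$ has length at most
$\Lambda$.
\end{theorem}

\begin{proof}
Call an obtuse moment {\em late\/} if $s>150\dg$, and call a late moment
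{\em regular\/} if $r+\ell\le300\dg$. If $t'<t$ are regular, then
$s(t')>s(t_*)$, so $t'>t_*$. By Lemma~\ref{past}, $r$ is nondecreasing and
$m$ is nonincreasing on the set of regular moments. Let $a$ be the supremum
of $120\dg$ and of the values $\min(r,m)$ at regular moments. Then
$a\le150\dg$. Any two regular moments satisfy $\min(r',m')\le\max(r,m)$, so
each regular moment is of one of the types
$${\rm(I)}\ \ m\le a\le r,\qquad{\rm(II)}\ \ r\le a\le m,\qquad
{\rm(III)}\ \ r,m<a=120\dg .$$
At late moments put $\theta=2(h_a(s)-h)$.

\smallskip
{\em Step 1. We have $\theta\ge0$ at all late moments.}
At an irregular moment (\ref{env}) gives $h\le h_{150\dg}(s)\le h_a(s)$. For
type (III), (\ref{half2}) gives $h\le h_{(r+c)/2}(s)\le h_{120\dg}(s)$.

For type (II) we have $\alpha\le a-\pi/2$ and $b/2\le s-m\le s-a$, and the
two differences add up to $\zeta/2$. Since $(\log\tan)'\ge2$, this gives
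$\tan\alpha\tan\frac b2\le e^{-\zeta}\tanh h_a$. By (\ref{half2}),
\begin{equation}\label{II}
\theta\ge2(1-e^{-\zeta})\tanh h_a+\xi\cot(s-a)\ge0 .
\end{equation}

For type (I) put $\lambda=r-a$, $\nu=a-m$, $z=\zeta/2$, $Y=2a-s$ and $Z=s-a$.
Then $Z\le Y$, and (\ref{half}) becomes
$$e^{2h}=\frac{\sin(Z-\lambda-z)\sin(Y+\lambda-\nu)}{\sin(Z+\nu)\sin(s-z)} .$$
For $\lambda=\nu=z=0$ the right side is $e^{2h_a}$. Raise first $\lambda$,
then $\nu$, then $z$ from zero to their actual values. All four arguments
stay in $(0,\pi)$, and in the three stages $\theta$ grows at the rates
\begin{equation}\label{rates}
\begin{gathered}
\cot(Z-\lambda)-\cot(Y+\lambda),\qquad
\frac{\sin r}{\sin(Y+\lambda-\nu)\sin(Z+\nu)},\\
\cot(Z-\lambda-z)-\cot(s-z).
\end{gathered}
\end{equation}
These are nonnegative, which completes the step.

\smallskip
{\em Step 2. Reduction of the range of $a$.}
By (\ref{L}) and Step 1, $L\le2\pi+E+J(a)$. The function $J$ increases on
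$[120\dg,125\dg]$, by (\ref{model}) and the monotonicity of $F$. It decreases
on $[137\dg,150\dg]$, because there $2a-s\ge90\dg$. By (\ref{J}),
$J(125\dg)<0.6382$ and $J(137\dg)<0.6370$, while $\Lambda-2\pi>0.6613$. In
view of (\ref{E}) we are done unless
$$125\dg\le a\le137\dg .$$
By (\ref{model}) we are also done unless $\mu=E-F(a)$ is positive. Note that
$\mu<0.023$.

\smallskip
{\em Step 3. We have $\theta\ge2\mu$ at all late moments with $s\ge155\dg$.}
At an irregular moment
$$\theta\ge\log\frac{\sin(2a-s)}{\sin(300\dg-s)}
\ge\log\frac{\sin70\dg}{\sin120\dg}>0.08,$$
since the first quotient decreases with $s$. So consider a regular moment,
necessarily of type (I) or (II), and suppose that $\theta<2\mu<0.046$. Put
$$(k,\delta_0)=(0.33,\ 0.14)\ \mbox{ if }a\le129\dg,\qquad
(k,\delta_0)=(0.55,\ 0.084)\ \mbox{ if }a>129\dg,$$
so that $k\delta_0>0.046$. For type (II) set $\nu=0$. We first show that
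\begin{equation}\label{lin}
\theta\ge k\delta+0.25\,\nu\qquad\mbox{and}\qquad\nu<0.06 .
\end{equation}

For type (II), use $\tanh h_a\ge\tan47\dg\tan18\dg>0.348$ and
$\cot(s-a)\ge\cot55\dg>0.7$ in (\ref{II}). This gives first $\zeta<0.07$, and
then $\theta\ge0.67\,\zeta+0.7\,\xi\ge k\delta$.

For type (I) we have $\delta=\lambda+\nu+3z$. Put $\beta=\pi-a$. The first
rate in (\ref{rates}) is at least $\cot\beta-\cot(2a-\pi)$. This increases
with $a$, and exceeds $0.336$ at $125\dg$ and $0.597$ at $129\dg$. So the
first rate is at least $k$, and $\lambda<\delta_0$. While $\nu\le0.06$, the
second rate is at least
$$\frac{\sin(\beta-\delta_0)}{\sin(\beta+0.06)}>0.8,$$
the worst cases being $\beta=51\dg$ and $\beta=43\dg$ in the two ranges.
Hence $\nu<0.06$. While $z\le0.03$, the third rate is at least
$\cot55\dg+\cot(25\dg+0.03)>2.6$. Hence $z<0.03$. Altogether
$\theta\ge k\lambda+0.8\,\nu+2.6\,z$, which proves (\ref{lin}).

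It follows that $\delta<\delta_0$ and $m>120\dg$. For both types
$a-\delta\le c\le a$, so Lemma~\ref{early} applies. Its constant $\kappa$
increases with $c$ and $\delta$. It is less than $0.16$ at
$(c,\delta)=(129\dg,0.14)$, and less than $0.27$ at $(137\dg,0.084)$. Thus
$\kappa\le k/2$.

At an obtuse moment $t'>t_*$ with $s'\le150\dg$, Lemma~\ref{past} gives
$(r'+\ell')/2\ge m'\ge m$. So $h'\le h_m(s')$ by (\ref{env}). Therefore
$$E\le\kappa\delta+F(m).$$
If $m\ge a$, then $F(m)\le F(a)$. If $m=a-\nu$, then
$\rho_a(s)\ge\rho_m(s-\nu)$, and so $F(m)\le F(a)+2\cdot0.061\,\nu$. In
either case $\mu\le\kappa\delta+0.122\,\nu\le\theta/2$, by (\ref{lin}). This
contradiction completes the step.

\smallskip
{\em Step 4. Conclusion.}
For $s\ge155\dg$ we have $70\dg\le2a-s\le119\dg$, so
$e^{2h_a-\mu}\ge0.85/(\pi-s)>1$. By Step 3, and trivially where $\rho=0$,
$$\rho_a-\rho\ge\cosh h_a-\cosh(h_a-\mu)\ge\mu\sinh(h_a-\mu/2).$$
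Consequently
$$2\int_{155\dg}^{180\dg}(\rho_a-\rho)\,ds\ge
\mu\int_0^{25\dg}\Bigl(\sqrt{\frac{0.85}u}-\sqrt{\frac u{0.85}}\Bigr)du
=1.009\ldots\cdot\mu>\mu .$$
Together with Step 1 this gives
$L\le2\pi+E+J(a)-\mu=2\pi+F(a)+J(a)\le\Lambda$.
\end{proof}

\begin{theorem}\label{upper}
Every shortest path on the boundary of a convex body in ${\mathbb R}^3$ has
total curvature at most $2\Lambda$.
\end{theorem}

\begin{proof}
For smooth bodies of positive curvature this follows from
Theorems~\ref{splitting} and~\ref{length}. Any convex body is a limit of such
bodies. A shortest path on the limit is a pointwise limit of shortest paths
on the approximating bodies, and total curvature is lower semicontinuous
under pointwise convergence; see \cite{LP} for both facts.
\end{proof}

\section{Total curvature close to $2\Lambda$: an example}\label{ex}

The construction has four steps. The first two produce a self-expanding curve
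of length close to $\Lambda$. The last two turn it into the tangent
indicatrix of each half of a shortest path.

\smallskip
{\em Step 1. A planar zigzag} (compare \cite{IKL}).
Join, end to end, cycloidal arcs numbered $j=0,1,2,\ldots$, where the $j$-th
arc has velocity
$$\sin\vartheta\cdot\bigl((-1)^j\sin\vartheta,\ \cos\vartheta\bigr),
\qquad0\le\vartheta\le\pi/2 .$$
Each arc has length $1$, rises by $1/2$, and crosses a fixed vertical strip
of width $\pi/4$. Stop after an even-numbered arc, and continue horizontally
to the right for length $1$. Let $y(t)$ be this curve, parametrized by arc
length. We claim that $(y(t)-y(s))\cdot y'(t)\ge0$ for $s<t$.

This is clear if $y(t)$ is on the last segment, or if both points are on one
arc. Let $y(t)$ have parameter $\vartheta$ on arc $j$. Among the points of
arc $j-1$, the product is least at the parameter $\pi/2-\vartheta$, where it
equals
$$\int_0^\vartheta\bigl(\sin u\cos(\vartheta-u)
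-\cos u\sin(\vartheta-u)\bigr)du=0 .$$
All earlier arcs lie in the strip below the initial point of arc $j-1$, and
that point is on the side of the strip towards which arc $j$ is heading. The
claim follows.

Fix a small $\eta>0$ and put $\tilde y(t)=y(t)+(0,\eta t)$. Then
\begin{equation}\label{drift}
(\tilde y(t)-\tilde y(s))\cdot\tilde y'(t)\ge\eta^2(t-s).
\end{equation}
The vertical velocity of $\tilde y$ is at least $\eta$, and at each corner
the curve turns by less than $\pi/2$.

\smallskip
{\em Step 2. A spherical curve.}
Let $a=\arccos(-2/\pi)$, so that $2a+\pi\sin a=\Lambda$. Regard $\e\tilde y$
as a curve on $S^2$ in Mercator coordinates, with the meridians vertical.
Place it, and choose the number of arcs, so that its distance from the north
pole increases from $\eta$ to $a+O(\e)$. Then continue along the parallel
through longitude $\pi-2\e$, in the same sense as the last segment. Call the
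resulting piecewise $C^1$ curve $x$. For small $\e$ it turns by less than
$\pi/2$ at each corner, and
\begin{equation}\label{strict}
(x(t)-x(s))\cdot x'(t)>0\qquad(s<t)
\end{equation}
for both one-sided derivatives.

Indeed, if $x(t)$ is on the parallel, then its longitude exceeds that of
$x(s)$ by an amount in $(0,\pi)$. Now let both points be on the zigzag, with
parameters as in Step 1. If $t-s>M$, the great circle arc from $x(s)$ arrives
at $x(t)$ at an angle $O(1/M)$ with the meridian, uniformly in $\e$. The
angle between the velocity and the meridian is at most $\pi/2-\eta/2$. So
(\ref{strict}) holds if $M$ is large in terms of $\eta$. For $t-s\le M$ and
small $\e$ it follows from (\ref{drift}), since Mercator coordinates are
conformal.

As $\e\to0$, the lower limit of the length of $x$ is at least
$(a-\eta)/(\frac12+\eta)+\pi\sin a$. This tends to $\Lambda$ as $\eta\to0$.
Fix such a curve $x$.

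\smallskip
{\em Step 3. Discs and cones.}
Choose points $o_0,\ldots,o_{N+1}$ on $x$, starting at its initial point and
continuing as long as possible, each being the first point after its
predecessor at spherical distance $2\varrho$ from it. For small $\varrho$,
$$(o_i-o_j)\cdot(o_{i+1}-o_i)>0\qquad(j<i).$$
For points close to each other on $x$ this holds because any two tangent
vectors of a short arc of $x$ make an acute angle. For the other pairs it
follows from (\ref{strict}) by compactness.

Let $D_i$ be the spherical disc with centre $o_i$ and radius $\varrho$. Let
$T_i$ be the point where $D_i$ touches $D_{i+1}$, and let $n_i$ be the unit
vector along $o_{i+1}-o_i$. Then $D_i$ touches the plane $n_i^\perp$ at $T_i$
from the negative side, and all $D_j$ with $j<i$ lie strictly on that side.
Also $o_i=T_{i-1}\cos\varrho+n_{i-1}\sin\varrho$. By lower semicontinuity of
length, for small $\varrho$ the sum $\sum\angle(T_{i-1},T_i)$ is at least the
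length of $x$, up to an arbitrarily small error.

We choose pointed polyhedral cones $C_0,\ldots,C_N$ so that
\begin{enumerate}
\item $T_i$ is in the relative interior of a facet of $C_i$ with outer normal
$n_i$;
\item $C_i\setminus\{0\}$ is strictly on the negative side of $n_j^\perp$ for
all $j>i$;
\item for $i\ge1$, the interior of $C_i$ contains $C_{i-1}\setminus\{0\}$ and
$D_i\setminus\{T_i\}$.
\end{enumerate}
For $C_0$ take a very thin cone about $T_0$. For $C_i$ take a polyhedral cone
slightly larger than the convex cone spanned by $C_{i-1}\cup D_i$, and cut it
by $n_i^\perp$.

\smallskip
{\em Step 4. Cutting.}
Let $K$ be a polytope with vertices $p$ and $q$, whose tangent cone at $p$ is
$C_{i-1}$. Suppose that the shortest path $P$ from $p$ to $q$ is unique and
runs along no edge. Suppose also that it starts in a direction $T$ close to
$T_{i-1}$, so that it starts inside the facet $G$ with outer normal
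$n=n_{i-1}$. Put
$$p_\e=p+\e T-\e^2n,\qquad K_\e=K\cap(p_\e+C_i).$$
For small $\e$ the point $p_\e$ is interior to $K$, so the tangent cone of
$K_\e$ at $p_\e$ is $C_i$. By property (3), $K_\e$ differs from $K$ only
within distance $O(\e)$ of $p$.

\begin{lemma}\label{cut}
For small $\e$ the shortest path from $p_\e$ to $q$ on $\bd K_\e$ is unique,
runs along no edge, and has one segment more than $P$. The direction of its
first segment is arbitrarily close to $T_i$ if $T$ is close enough to
$T_{i-1}$ and $\e$ is small enough. The directions of the other segments tend
to those of $P$ as $\e\to0$.
\end{lemma}

\begin{proof}
Let $P_\e$ be any shortest path from $p_\e$ to $q$. The intrinsic metrics
converge and $P$ is unique, so $P_\e\to P$. Hence $P_\e$ contains a point
$v_\e\in G$ which tends to a fixed inner point of the first segment of $P$.
Let $z_\e$ be the last point of $P_\e$ on the boundary of $p_\e+C_i$. It lies
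on $\bd K$, and it precedes $v_\e$. For
$$Z\in\Sigma=\{Z\in\bd C_i:\ Z\cdot n=1\}$$
and small $\e$, the broken line $[p_\e,\,p_\e+\e^2Z,\,v_\e]$ lies on
$\bd K_\e$. Its length is
\begin{equation}\label{broken}
|v_\e-p_\e|+\e^2\bigl(|Z|-Z\cdot T+o(1)\bigr),
\end{equation}
uniformly for bounded $Z$. Since $T$ is interior to $C_i$, there is a
constant $c>0$ with
$$|z_\e-p_\e|+|v_\e-z_\e|\ge|v_\e-p_\e|+c|z_\e-p_\e| .$$
So $|z_\e-p_\e|=O(\e^2)$, and therefore $z_\e\in G$. Thus $P_\e$ begins with
the broken line $[p_\e,z_\e,v_\e]$. By (\ref{broken}), every limit point of
$(z_\e-p_\e)/\e^2$ minimizes $|Z|-Z\cdot T$ on $\Sigma$.

For $Z\cdot n=1$, the inequality $|Z|-Z\cdot T_{i-1}\le\tan\varrho$ is
equivalent to $Z\cdot o_i\ge|Z|\cos\varrho$, that is, to $Z/|Z|\in D_i$. By
property (3), for $T=T_{i-1}$ the only minimizer is on the ray through $T_i$.
The function is at least $c|Z|$ on $\Sigma$, uniformly for $T$ near
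$T_{i-1}$. So for such $T$ all minimizers are near this one.

A shortest path does not pass through vertices, so $P$ crosses edges
transversally. Hence all the paths $P_\e$ visit the same sequence of facets:
the facet of $p_\e+C_i$ with normal $n_i$, followed by the facets visited by
$P$. Unfolding this sequence shows that $P_\e$ is unique. The convergence of
the remaining directions follows from $P_\e\to P$.
\end{proof}

Start with the intersection of $C_0$ and its mirror image in the
perpendicular bisector of $[0,T_0]$. This is a polytope with vertices $0$ and
$T_0$, and the unique shortest path between them is a diagonal of a facet.
Apply Lemma~\ref{cut} at the first vertex for $i=1,\ldots,N$. Then apply it
at the second vertex, with the mirror images of the cones. If the successive
values of $\e$ are small enough, the directions of the resulting path are
arbitrarily close to $T_N,\ldots,T_1,T_0$, followed by the negatives of the
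mirror images of $T_1,\ldots,T_N$. Its total curvature is then arbitrarily
close to $2\sum\angle(T_{i-1},T_i)$. With Theorem~\ref{upper} we obtain the
following.

\begin{theorem}\label{example}
For every $\e>0$ there is a convex polytope in ${\mathbb R}^3$ with two
vertices joined by a unique shortest path $P$, such that $t(P)>2\Lambda-\e$.
Hence
$$\sup\mathcal T=2\pi+4\arcsin\frac2\pi+2\sqrt{\pi^2-4} .$$
\end{theorem}

\begin{remark}
The constant in Theorem~\ref{length} is also sharp, since otherwise the proof
of Theorem~\ref{upper} would contradict Theorem~\ref{example}.
\end{remark}

\begin{remark}
In the example almost all of the curvature is concentrated in arbitrarily
small neighbourhoods of the two endpoints. At each end the zigzag accounts
for $2\arccos(-2/\pi)$, and the half parallel for $\sqrt{\pi^2-4}$.
\end{remark}

\end{document}
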